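\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\| #1\|}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title[Radial MKG in the critical Sobolev space]{Global well-posedness and modified scattering for the $3$D Maxwell--Klein--Gordon system with radial data in the critical Sobolev space}
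\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q61, 35B40; Secondary: 35L71.}
\keywords{Maxwell--Klein--Gordon system, critical regularity, modified scattering, null coordinates, conformal transformation}

\begin{abstract}
We prove that the Maxwell--Klein--Gordon system on $\R^{1+3}$, with or without a defocusing cubic term, is globally well-posed for all radial data in the scaling critical space $\dot H^{1/2}\times\dot H^{-1/2}$. There is no restriction on the size of the data or on the charge. The critical norm, which no conservation law controls, stays bounded, and the solution approaches a free wave up to a logarithmic phase. The proof uses gauge invariant pointwise inequalities in null coordinates, in which the charge appears as the area enclosed by a plane curve. These are combined with an energy inequality for the incoming part of the field and a conformal transformation.
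\end{abstract}

\maketitle

\section{Introduction}

\noindent We study the spherically symmetric Maxwell--Klein--Gordon system in the Coulomb gauge. The spatial components of the electromagnetic potential vanish in this setting, and the system reads
\begin{equation}\label{MKG}
\left\{
\begin{aligned}
&D_t^2\phi-\Delta\phi+\lambda|\phi|^2\phi=0,\qquad \Delta A=\im(\bar\phi D_t\phi),\qquad (t,x)\in\R\times\R^3,\\
&(\phi,D_t\phi)|_{t=0}=\Phi=(\phi_0,\phi_1).
\end{aligned}\right.
\end{equation}
Here $\phi$ is complex valued and radial, $A$ is real valued and vanishes at spatial infinity, $D_t=\pa_t+iA$, and $\lambda\geq0$. The usual massless Maxwell--Klein--Gordon system is the case $\lambda=0$. Smooth solutions conserve the energy and the charge,
\[
\int_{\R^3}\Big(\frac12|D_t\phi|^2+\frac12|\nabla\phi|^2+\frac12|\nabla A|^2+\frac\lambda4|\phi|^4\Big)dx,
\qquad Q_\infty=\frac1{4\pi}\im\int_{\R^3}\bar\phi D_t\phi\,dx .
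\]
The scaling $(\phi,A)(t,x)\mapsto\kappa(\phi,A)(\kappa t,\kappa x)$ preserves \eqref{MKG} and the norm of $\vec\phi=(\phi,D_t\phi)$ in
\[
\HH=\dot H^{1/2}_{\rm rad}(\R^3)\times\dot H^{-1/2}_{\rm rad}(\R^3).
\]
The charge is scale invariant but has no sign, so it gives no bound on this norm. By Newton's formula,
\begin{equation}\label{newton}
A(t,x)=-\frac1{4\pi}\im\int_{\R^3}\frac{(\bar\phi D_t\phi)(t,y)}{\max(|x|,|y|)}\,dy .
\end{equation}
Hardy's inequality and interpolation show that multiplication by $\min(1,r/|y|)$ is bounded on $\dot H^{1/2}(\R^3)$, uniformly in $r>0$. Hence \eqref{newton} makes sense for $\vec\phi(t)\in\HH$, and $|A(t,x)|\les|x|^{-1}\norm{\vec\phi(t)}_\HH^2$.

Eardley and Moncrief \cite{EM} proved that smooth solutions are global, without any symmetry. For $\lambda=0$, Klainerman and Machedon \cite{KM} obtained global well-posedness in the energy space. Local well-posedness in $H^s\times H^{s-1}$ was proved by Cuccagna \cite{Cu} for $s>\frac34$ and by Machedon and Sterbenz \cite{MS} for $s>\frac12$. Keel, Roy and Tao \cite{KRT} proved global well-posedness for $s>\frac{\sqrt3}2$. These works leave open the critical exponent $s=\frac12$.

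The critical problem is better understood in higher dimensions. Small data were treated by Rodnianski and Tao \cite{RT} in dimensions $d\geq6$ and by Krieger, Sterbenz and Tataru \cite{KST} for $d=4$. When $d=4$ the energy controls the critical norm, and the large data problem was solved by Oh and Tataru \cite{OT} and by Krieger and L\"uhrmann \cite{KL}.

In three dimensions, the long time behavior has been described for data in weighted energy spaces. We refer to Lindblad and Sterbenz \cite{LS} for small data, to \cite{YY,WYY} for large data, and to Candy, Kauffman and Lindblad \cite{CKL} for the logarithmic phase produced by a nonzero charge.

For real data we have $A=0$, and \eqref{MKG} with $\lambda=1$ is the defocusing cubic wave equation. Dodson \cite{Do} proved that all its solutions with data in $\HH$ are global and scatter. He splits the data into a part of finite energy and a part of small critical norm, following the Fourier truncation method of \cite{Bo,KPV}, and treats large times in hyperbolic coordinates. An analogous theorem for the radial cubic Schr\"odinger equation was recently obtained in \cite{CSSWZ}.

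We solve the critical problem for radial charged fields. Let $\vec S(t)$ be the free wave group on $\HH$. We call $\Phi$ \emph{smooth} if its components are radial and belong to $C_c^\infty(\R^3)$. Such data are dense in $\HH$, and they generate global smooth solutions by \cite{EM}.

\begin{theorem}\label{main}
Let $\lambda\geq0$ and $\Phi\in\HH$. There is a unique $\vec\phi\in C(\R;\HH)$ such that, whenever smooth data $\Phi_n$ converge to $\Phi$ in $\HH$, the corresponding solutions $\vec\phi_n$ converge to $\vec\phi$ in $C([-T,T];\HH)$ for every $T$. With $A$ given by \eqref{newton}, it solves \eqref{MKG} in the sense of distributions on $\{x\neq0\}$, and it depends continuously on $\Phi$ in the same topology. Moreover,
\begin{equation}\label{bounds}
\sup_{t\in\R}\norm{\vec\phi(t)}_{\HH}+\norm{\phi}_{L^4(\R\times\R^3)}+\norm{|x|^{-1}\phi}_{L^2(\R\times\R^3)}<\infty,
\end{equation}
and there are $\Phi_\pm\in\HH$ such that
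\begin{equation}\label{scatter}
\lim_{t\to\pm\infty}\norm{e^{i\vartheta(t)}\vec\phi(t)-\vec S(t)\Phi_\pm}_{\HH}=0,
\end{equation}
where
\begin{equation}\label{phase}
\vartheta(t):=\int_{\pm1}^tA(s,|s|)\,ds=\mp\big(Q_\infty+o(1)\big)\log|t|\qquad\text{as }t\to\pm\infty .
\end{equation}
\end{theorem}

\begin{remark}
1. To our knowledge, this is the first large data result for the three-dimensional Maxwell--Klein--Gordon system at critical regularity. For real data it gives another proof of the scattering theorem of \cite{Do}. Dodson also shows that the spacetime bound depends only on the norm of the data. We do not prove this: our bounds depend on the profile of $\Phi$.
\smallskip

2. The term $A\pa_t\phi$ is not perturbative. Since $A$ behaves like $|x|^{-1}$, the phase acquired along a light ray diverges logarithmically both at the axis and at infinity. We therefore integrate the equations over null rectangles which touch the axis at one corner. The resulting inequalities involve only $|\phi|$ and the curvature.
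\smallskip

3. The charge density of the high frequencies does not oscillate, and the energy of their electric field is in general infinite. We remove the rough part of this field from the energy, but keep a part of bounded variation, which records the charge carried by the high frequencies.
\end{remark}

We now outline the proof. We first show that the scale invariant norm $\norm{|x|^{1/2}\phi}_{L^8_{t,x}}$ controls a smooth solution, as well as the difference of two solutions in a null gauge. Theorem \ref{main} is then a consequence of the following a priori bound.

\begin{proposition}\label{apriori}
Let $\Phi_n$ be smooth data which converge in $\HH$. Then the corresponding solutions of \eqref{MKG} satisfy
\[
\sup_n\norm{|x|^{1/2}\phi_n}_{L^8(\R\times\R^3)}<\infty .
\]
\end{proposition}

Outside a large light cone this norm is small. A conformal transformation maps the interior of the cone onto a bounded region, as in Christodoulou's conformal method \cite{Ch2}. There we split the data as in \cite{Bo,KPV,Do}, at a frequency selected by the pigeonhole principle. Near the axis the problem is then perturbative. Away from the axis we use the almost monotonicity of the incoming energy. For the semilinear wave equation the monotonicity of this quantity was exploited by Shen \cite{Sh}.

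Section \ref{tools} contains the basic estimates and the null formulation of \eqref{MKG}, and Section \ref{perturbation} the perturbation theory. In Section \ref{gwp} we deduce Theorem \ref{main} from Proposition \ref{apriori}, which is proved in Section \ref{spacetime}.

We close with some notation. We write $X\les Y$ if $X\leq CY$ with $C$ depending only on $\lambda$, and we indicate any further dependence by a subscript. Radial functions are regarded as functions of $r=|x|$. We use
\[
u=t-r,\qquad v=t+r,\qquad \ell=v-u=2r,\qquad d\mu=\ell^{-2}\,du\,dv
\]
on the half-plane $\{u<v\}$. We write $\norm{b}_p=\norm{b}_{L^p(\mu)}$, whereas $\norm{\cdot}_{L^p}$ always refers to Lebesgue measure. Functions defined on part of the half-plane are extended by zero. For a function $f$ of one variable we put $\delta f(u,v)=f(v)-f(u)$.

\section{Basic tools and the equations in null coordinates}\label{tools}

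\subsection{Some estimates on the half-plane}
Let $b^{[\ell]}(u)=b(u,u+\ell)$ and $N_pb(\ell)=\ell^{-1/p}\norm{b^{[\ell]}}_{L^p(\R)}$, so that $\norm b_p$ is the norm of $N_pb$ in $L^p(d\ell/\ell)$. A \emph{cell} is a set $\{v\in J,\ |J|\leq\ell\leq2|J|\}$, where $J$ is a bounded interval. Every cell has $\mu$-measure $\frac12$. We define
\[
\norm b_{X^p}=\norm b_p+\sup_{\ell>0}N_pb(\ell),\qquad
\norm b_*=\sup_{S\text{ a cell}}\norm{b\one_S}_4\leq\min(\norm b_4,\norm b_\infty).
\]
For an interval $I$ let $[f]_I=\norm{\delta f\,\one_{I\times I}}_2$, and let $[f]=[f]_\R$. The latter is a constant multiple of the norm of $\dot H^{1/2}(\R)$, which we regard as a space of functions modulo constants. The embedding $\dot H^{1/2}\subset\dot B^{1/p}_{p,2}$ and the characterization of Besov spaces by differences give
\begin{equation}\label{besov}
\norm{\delta f}_{X^p}\les[f],\qquad 2\leq p\leq8 .
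\end{equation}

Let $\Pi(u,v)=\{(u',v'):u'<u<v'<v\}$. For $b,c\geq0$ we set
\begin{align*}
\TT^0_Kb(u,v)&=2\iint_{\Pi(u,v)}|K(u',v')|\,b(u',v')\,d\mu(u',v'),\\
\TT_Kb(u,v)&=2\iint_{\Pi(u,v)}|K(u',v')|\big(b(u',v')+b(u,v')\big)\,d\mu(u',v'),\\
\cS_K(b,c)(u,v)&=(c\,\TT_Kb)(u,v)+2\iint_{\Pi(u,v)}|K(u',v')|\big(b(u',v')+b(u,v')\big)c(u,v')\,d\mu(u',v').
\end{align*}

\begin{lemma}\label{rectangle}
We have
\begin{align}
\norm{\TT^0_Kb}_{X^p}\leq\norm{\TT_Kb}_{X^p}&\les\norm K_*\norm b_p,&&2\leq p\leq8,\label{T}\\
\norm{\cS_K(b,c)}_p&\les\norm K_*\norm b_{2p}\norm c_{2p},&&2\leq p\leq4.\label{S}
\end{align}
For $2\leq p\leq4$ we also have $\norm{\cS_K(b,c)}_{X^p}\les\norm K_*\norm b_{2p}\norm c_{X^{2p}}$.
\end{lemma}

\begin{proof}
Assume $\norm K_*=1$. Parametrize $\Pi(u,v)$ by $s=v'-u\in(0,\ell)$ and $\ell'=v'-u'\in(s,\infty)$. For dyadic $S\leq L$, the part where $S\leq s\leq2S$ and $L\leq\ell'\leq2L$ lies in a cell and has measure at most $S/L$. The integral of $|K|^2$ over it is thus at most $(S/L)^{1/2}$. Summing in $S$ and $L$, we get
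\[
\iint_{\Pi(u,v)}|K|^2\Big(\frac s\ell\Big)^{1/8}\Big(\frac{\ell'}s\Big)^{1/4}d\mu\les1 .
\]
By the Cauchy--Schwarz inequality,
\[
\TT_Kb(u,u+\ell)^2\les\int_0^\ell\!\!\int_s^\infty\Big(b^{[\ell']}(u+s-\ell')^2+b^{[s]}(u)^2\Big)\Big(\frac\ell s\Big)^{1/8}\Big(\frac s{\ell'}\Big)^{1/4}\frac{d\ell'\,ds}{\ell'^2}.
\]
We take the norm in $L^{p/2}(du)$ and use Minkowski's inequality. Integrating out $s$ in the first term and $\ell'$ in the second, we find
\[
N_p(\TT_Kb)(\ell)^2\les\int_0^\infty\Big(\frac{\ell'}\ell\Big)^{2/p}\min\Big\{\Big(\frac\ell{\ell'}\Big)^{1/8},\Big(\frac\ell{\ell'}\Big)^{5/4}\Big\}N_pb(\ell')^2\,\frac{d\ell'}{\ell'}.
\]
The kernel is at most $\min(\ell/\ell',\ell'/\ell)^{1/8}$, so \eqref{T} follows from Young's inequality. The remaining bounds follow from \eqref{T}, H\"older's inequality and
\[
\cS_K(b,c)\les c\,\TT_Kb+\big(\TT_K(b^2)\,\TT_K(c^2)\big)^{1/2}.\qedhere
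\]
\end{proof}

For $f\in C^1([u,v])$ we define
\[
\cA f(u,v)=\im\int_u^v\overline{\delta f(u,y)}\,f'(y)\,dy .
\]
This is twice the signed area between the arc $f([u,v])$ and its chord. As in rough path theory \cite{Ly}, the data will enter our estimates through the increments $\delta f$ and the area $\cA f$.

\begin{lemma}[Area estimate]\label{area}
We have $|\cA f(u,v)|\les[f]_{(u,v)}^2+Hf(u,v)^2$, where
\[
Hf(u,v)=\int_u^v\Big(\frac{|\delta f(u,y)|}{y-u}+\frac{|\delta f(y,v)|}{v-y}\Big)dy
\quad\text{satisfies}\quad\norm{Hf}_{X^p}\les[f],\quad2\leq p\leq8 .
\]
In particular, $\norm{\cA f-\cA\tilde f}_*\les[f-\tilde f]\,([f]+[\tilde f])$.
\end{lemma}

\begin{proof}
Let $m(y,z)$ be the mean of $f$ over $[y,z]$, so that $m(y,y)=f(y)$. Apply Stokes' formula to $\im\big(\overline{(m-f(u))}\,dm\big)$ on the triangle $u\leq y\leq z\leq v$. The diagonal contributes $\cA f(u,v)$. We have $\pa_zm=(f(z)-m)/(z-y)$, and hence
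\[
|\pa_zm|^2\leq(z-y)^{-3}\int_y^z|\delta f(y',z)|^2dy'.
\]
A similar bound holds for $\pa_ym$. So the interior contributes at most $2\iint|\pa_ym||\pa_zm|\les[f]^2_{(u,v)}$. Next,
\[
|\pa_zm(u,z)|\leq\frac{|\delta f(u,z)|}{z-u}+\frac1{(z-u)^2}\int_u^z|\delta f(u,y)|\,dy,
\]
and similarly on the side $z=v$. Thus $m$ maps the two remaining sides to a curve which starts at $f(u)$ and has length at most $2Hf(u,v)$. They contribute at most $4Hf(u,v)^2$.

Minkowski's inequality gives $N_p(Hf)(\ell)\leq2\int_0^\ell(s/\ell)^{1/p}N_p(\delta f)(s)\,ds/s$, and the bound for $Hf$ follows from \eqref{besov}. Consequently $\norm{\cA f}_*\les[f]^2$. The last assertion follows by polarization.
\end{proof}

\begin{lemma}\label{compact}
Let $I$ be an interval, and suppose that $|\delta f_n|\leq b_n$ on $\{u<v\}\cap(I\times I)$, where $b_n$ converges in $L^2(\mu)$. Then a subsequence of $f_n$ converges for the seminorm $[\,\cdot\,]_I$.
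\end{lemma}

\begin{proof}
By Rellich's theorem, after subtracting constants, a subsequence of $f_n$ converges almost everywhere. Now apply the dominated convergence theorem with the convergent majorants $b_n$.
\end{proof}

\subsection{The reduced system}\label{reduction}
Let $(\phi,A)$ be the solution with smooth data $\Phi$. Put
\[
\psi=r\phi,\qquad Q(t,r)=\int_0^r\im(\bar\psi D_t\psi)\,dr',\qquad\text{so that}\qquad A=-\int_r^\infty\frac{Q}{r'^2}\,dr' .
\]
We extend $\psi,Q$ as odd functions and $A$ as an even function of $r\in\R$. Then $Z=D_t\psi+\pa_r\psi$ satisfies
\begin{equation}\label{Z}
(\pa_t-\pa_r+iA)Z=-r^{-2}(\lambda|\psi|^2+iQ)\psi ,
\end{equation}
and local conservation of charge gives $(\pa_t+\pa_r)Q=\im(\bar\psi Z)$. Define $f_t$, up to a constant, by
\begin{equation}\label{ft}
f_t'(y)=\tfrac12Z(t,y-t).
\end{equation}
Then $r^{-1}\delta f_{t_0}(u,v)$ is the free wave with data $\vec\phi(t_0)$ at time $t_0$. For radial $\phi_0$, the norm $\norm{\phi_0}_{\dot H^s(\R^3)}$ is a constant multiple of $\norm{r\phi_0}_{\dot H^s(\R)}$. Hence $\Phi\mapsto f_0$ extends to an isomorphism of $\HH$ onto $\dot H^{1/2}(\R)$, which maps $\vec S(-t)\vec\phi(t)$ to $f_t$.

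We now pass to a null gauge. Null formulations of this kind are familiar from the self-gravitating scalar field, see \cite{Ch1,Chae}.

\begin{definition}\label{reduced}
Let $I=(\alpha,\beta)$ and $\Omega=\{v\geq\gamma(u)\}$, where $\gamma$ is continuous and nonincreasing. We allow either $I$ bounded, or $I=\R$ and $\gamma(u)=-u$. A \emph{reduced solution over $I$} with datum $f\in C^1$ consists of locally Lipschitz functions $\chi,G$ (complex) and $\theta,Q$ (real) on $\{\alpha\leq u\leq v<\beta\}$ such that
\begin{equation}\label{system}
\left\{
\begin{aligned}
\pa_v\chi+i\theta\chi&=f'(v)+G,&\qquad\pa_uG&=-\ell^{-2}K\chi,\\
\pa_vQ&=\im\big(\bar\chi(f'(v)+G)\big),&\pa_u\theta&=-2\ell^{-2}\im K,
\end{aligned}\right.
\qquad K=\one_\Omega(\lambda|\chi|^2+iQ).
\end{equation}
We require that $\chi=Q=0$ on $\{u=v\}$, and that $\theta=G=0$ on $\{u=\alpha\}$ and outside $\Omega$.
\end{definition}

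A solution with smooth data yields a reduced solution over $\R$ with $f=f_0$. Indeed, for $t,r\geq0$ we set
\begin{equation}\label{gauge}
\begin{gathered}
\Theta(t,r)=\int_0^tA(t',t+r-t')\,dt',\\
\chi=e^{i\Theta}\psi,\qquad\theta=\tfrac12A-\pa_v\Theta,\qquad G=\tfrac12e^{i\Theta}Z-f'(v).
\end{gathered}
\end{equation}
Since $\pa_u\Theta=\frac12A$ and $\pa_u\theta=-\frac12\pa_rA$, the system \eqref{system} follows from \eqref{Z} and the conservation of charge. On $\{t=0\}$ we have $\theta=G=0$, $\chi=\delta f$ and $Q=\cA f$; the last identity is the conservation of charge for the free wave. For $t<0$ we take these four identities as definitions. Note that
\begin{equation}\label{norms}
\norm{\chi\one_\Omega}_p^p=\frac1{8\pi}\int_0^\infty\!\!\int_{\R^3}|x|^{p-4}|\phi|^p\,dx\,dt .
\end{equation}

For any reduced solution, $\chi$ and $K$ are $O(\ell)$ on compact sets. All the norms used below are therefore finite on such sets.

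\begin{lemma}\label{pointwise}
A reduced solution satisfies, with $d=|\delta f|$,
\begin{align}
|\chi-\delta f|&\leq\TT_K|\chi|,\label{P1}\\
|\chi|&\leq d+\TT_Kd+\TT_K^0|\chi|,\label{P2}\\
|Q-\cA f|&\leq\cS_K(|\chi|,d+|\chi|).\label{P3}
\end{align}
\end{lemma}

\begin{proof}
The function $R=\chi-\delta f$ vanishes for $u=v$. It satisfies $\pa_vR=G-i\theta\chi$, or equivalently $\pa_vR+i\theta R=G-i\theta\,\delta f$. Since $\theta$ is real, $|R|$ is bounded both by $\int_u^v(|G|+|\theta\chi|)\,dv'$ and by $\int_u^v(|G|+|\theta|d)\,dv'$. Writing $G$ and $\theta$ as integrals in $u$, we obtain \eqref{P1} and \eqref{P2}. An integration by parts in $\int_u^v\bar Rf'\,dv'$ gives
\begin{equation}\label{Qformula}
Q-\cA f=\im\Big(\bar R\,\delta f+\int_u^v\big(\bar\chi G-\overline{\pa_vR}\,\delta f\big)(u,v')\,dv'\Big),
\end{equation}
which implies \eqref{P3}.
\end{proof}

\section{Perturbation theory}\label{perturbation}

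In this section we consider reduced solutions over $\R$, on a region
\[
P=P_{U,V}=\{u+v\geq0,\ u\leq U,\ u<v\leq V\},\qquad U,V\in(-\infty,\infty].
\]
At a point of $P$, the operators $\TT_K$, $\TT^0_K$ and $\cS_K$ involve $K$ and their arguments only on $P$. No constant will depend on $U$ or $V$, so in the proofs we may assume that $U$ and $V$ are finite. By a division of $P$ into \emph{slabs} we mean a partition into consecutive sets $E_j=P\cap\{u_{j-1}<u\leq u_j\}$, and we write $P_j=E_1\cup\dots\cup E_j$. At a point of $P_j$, the operators with kernel $K\one_{E_j}$ involve their arguments only on $E_j$.

\begin{lemma}\label{control}
Suppose that $[f]+\norm{\chi\one_P}_8\leq M$, and let $2\leq p\leq8$. Then $\norm{K\one_P}_*\les_M1$. If $b\geq0$ belongs to $L^p(\mu)$ on bounded sets and $b\leq b_0+\TT_K^0b$ on $P$, then
\begin{equation}\label{gronwall}
\norm{b\one_P}_p\les_M\norm{b_0\one_P}_p .
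\end{equation}
In particular,
\begin{equation}\label{linear}
\norm{\chi\one_P}_p\les_M\norm{\delta f\,\one_P}_p .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta>0$ be small. Divide $P$ into $O_{M,\eta}(1)$ slabs on each of which $d+|\chi|$ has $L^8(\mu)$ norm at most $\eta$. By \eqref{P3}, \eqref{S} and Lemma \ref{area},
\[
\norm{K\one_{P_j}}_*\les M^2+M^2\norm{K\one_{P_{j-1}}}_*+\eta^2\norm{K\one_{P_j}}_* .
\]
Induction on $j$ gives $\norm{K\one_P}_*\les_M1$. The same estimates now show that
\begin{equation}\label{Ksplit}
|K(u,v)|\les[f]^2_{(u,v)}+K^\flat(u,v)\quad\text{on }P,\qquad\norm{K^\flat}_4\les_M1 .
\end{equation}

The first term in \eqref{Ksplit} contains the Coulomb fields of concentrated charges, and a bounded number of slabs does not suffice to make it small. We refine the partition as follows. Choose $k=O_{M,\eta}(1)$ points $y_1,\dots,y_k$ such that $[f]_J^2\leq\eta$ for every open interval $J$ containing none of them. Let
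\[
\sigma(u,v)=\sum_{i=1}^k\frac{|(u,v)\cap(y_i,\infty)|}{v-u}\in[0,k].
\]
This function is nondecreasing in $u$ and in $v$. Along a line $\ell=\text{const}$, its derivative in $u$ is at least $1/\ell$ on the set $\mathcal W=\bigcup_i\{u<y_i<v\}$. Hence, for every $\sigma_0$, the set $\mathcal W\cap\{\sigma_0\leq\sigma<\sigma_0+\ep\}$ meets each cell in measure at most $\ep$.

Now divide $P$ into slabs on which $K^\flat$ has $L^4(\mu)$ norm at most $\eta$. Subdivide each slab according to the integer part of $\sigma/\ep$, where $M^2\ep^{1/4}=\eta$. In lexicographic order, this gives $O_{M,\eta}(1)$ sets $F_1,F_2,\dots$ with $\norm{K\one_{F_m}}_*\les\eta$. By monotonicity, if $(u,v)$ lies in $F_{\leq m}=F_1\cup\dots\cup F_m$, then so does $P\cap\Pi(u,v)$. Thus \eqref{T} yields
\[
\norm{b\one_{F_{\leq m}}}_p\leq\norm{b_0\one_P}_p+C_M\norm{b\one_{F_{\leq m-1}}}_p+C\eta\norm{b\one_{F_{\leq m}}}_p ,
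\]
and \eqref{gronwall} follows by induction. Finally, \eqref{linear} follows from \eqref{P2}, \eqref{gronwall} and \eqref{T}.
\end{proof}

\begin{proposition}[Stability]\label{stability}
If two reduced solutions, with data $f$ and $\tilde f$, satisfy the hypothesis of Lemma \ref{control}, then
\[
\norm{(K-\tilde K)\one_P}_*+\norm{(\chi-\tilde\chi)\one_P}_2+\norm{(\chi-\tilde\chi)\one_P}_8\les_M[f-\tilde f].
\]
\end{proposition}

\begin{proof}
Put $\xi=\chi-\tilde\chi$, $d_1=|\delta(f-\tilde f)|$ and $\tilde c=|\delta\tilde f|+|\tilde\chi|$. We have
\[
\pa_v\xi+i\theta\xi=(f-\tilde f)'+G-\tilde G-i(\theta-\tilde\theta)\tilde\chi .
\]
The proof of \eqref{P2} therefore gives
\begin{equation}\label{diff1}
|\xi|\leq d_1+\TT_Kd_1+\TT_{K-\tilde K}\tilde c+\TT_K^0|\xi| .
\end{equation}
In \eqref{Qformula}, the functions $G$, $\pa_vR=G-i\theta\chi$ and $R$ are real bilinear in $(K,\chi)$. Hence
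\begin{equation}\label{diff2}
|Q-\tilde Q|\leq|\cA f-\cA\tilde f|+\cS_K(|\chi|,d_1+|\xi|)+\cS_K(|\xi|,\tilde c)+\cS_{K-\tilde K}(\tilde c,\tilde c).
\end{equation}
Divide $P$ into slabs on which $\tilde c$ has $L^8(\mu)$ norm at most $\eta\leq1$, and let $D_j=\norm{(K-\tilde K)\one_{P_j}}_*$. Applying \eqref{gronwall} on $P_j$ to \eqref{diff1}, and then using \eqref{diff2}, we get
\[
\norm{\xi\one_{P_j}}_8+D_j\leq C_M\big([f-\tilde f]+D_{j-1}+\eta D_j\big),
\]
with $C_M$ independent of $\eta$. Choosing $\eta=(2C_M)^{-1}$, we obtain the first and third bounds by induction. The second then follows from \eqref{diff1} and \eqref{gronwall} with $p=2$.
\end{proof}

\section{Global well-posedness and scattering}\label{gwp}

Here we prove Theorem \ref{main}, taking Proposition \ref{apriori} for granted. Let $\Phi_n\to\Phi$ be smooth data. In this section $K_n$ stands for $\lambda|\psi_n|^2+iQ_n$ on the whole half-plane. The results above apply to negative times through the symmetry $(\phi,A)(t)\mapsto(\phi,-A)(-t)$.

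\subsection{Construction of the solution}
By Proposition \ref{apriori}, \eqref{norms} and Proposition \ref{stability}, $K_n$ converges in the norm $\norm\cdot_*$, and $\chi_n\one_\Omega$ converges in $L^2(\mu)\cap L^8(\mu)$. For $r_0>0$, H\"older's inequality on the dyadic pieces $r\sim L$ gives
\[
\Big\|\int_{r_0}^\infty\frac{|Q|}{r^2}\,dr\Big\|_{L^4_t(-T,T)}\les_{T,r_0}\norm Q_*\sum_{L\gtrsim r_0}L^{-3/4}\les_{T,r_0}\norm Q_* .
\]
We apply this to $Q_n-Q_m$. It shows that $A_n$ converges in $L^4_{t,\rm loc}H^1_{r,\rm loc}$ on $\{r>0\}$, and that the phases $\Theta_n$ in \eqref{gauge} converge locally uniformly there. Hence $\psi_n$ converges in $L^2(\mu)\cap L^8(\mu)$ to a function $\psi=r\phi$. By \eqref{norms} with $p=2$ and $p=4$, the two spacetime norms in \eqref{bounds} are finite.

Next we return to the time slices. Apply the reduction of Subsection \ref{reduction} with any initial time $t_0$ in place of $0$. Then \eqref{P1} gives $|\delta f_{n,t_0}|\leq|\psi_n|+\TT_{K_n}|\psi_n|$ on $\{t\geq t_0\}$. Let $\TT'$ denote the operator obtained from $\TT$ by reflecting time. On the whole half-plane we then have
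\[
|\delta f_{n,t_0}|\leq b_n:=|\psi_n|+\TT_{K_n}|\psi_n|+\TT'_{K_n}|\psi_n| .
\]
The right side does not depend on $t_0$, and it converges in $L^2(\mu)$ by \eqref{T}. So Lemma \ref{compact} shows that
\begin{equation}\label{precompact}
\{f_{n,t}:\ n\geq1,\ t\in\R\}\quad\text{is precompact in }\dot H^{1/2}(\R).
\end{equation}

By \eqref{ft}, the functions $Z_n(t)$ with $|t|\leq T$ lie in a compact subset of $\dot H^{-1/2}(\R)$. If $\zeta\in C_c^\infty(\R\setminus\{0\})$, then \eqref{Z} and the bounds above show that $\frac d{dt}\langle Z_n(t),\zeta\rangle$ is bounded in $L^2(-T,T)$. Such $\zeta$ are dense in $\dot H^{1/2}(\R)$. By the Arzel\`a--Ascoli theorem, $Z_n$ is precompact in $C([-T,T];\dot H^{-1/2})$. Equivalently, $\vec\phi_n$ is precompact in $C([-T,T];\HH)$. On $\{r\neq0\}$, $Z_n=(\pa_t+\pa_r+iA_n)\psi_n$ converges in distributions, so there is only one limit point $\vec\phi$.

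Interlacing two sequences shows that $\vec\phi$ depends only on $\Phi$, and a diagonal argument shows that $\Phi\mapsto\vec\phi$ is continuous. The convergences just obtained allow us to pass to the limit in \eqref{newton}, in the conservation of charge, and in \eqref{MKG} on $\{x\neq0\}$. Finally, \eqref{precompact} completes the proof of \eqref{bounds}.

\subsection{End of the proof of the main theorem}
It suffices to consider $t\to+\infty$. The statement \eqref{scatter} means that $e^{i\vartheta(t)}f_t$ converges in $\dot H^{1/2}(\R)$. In view of \eqref{precompact}, we need only prove that $\langle e^{i\vartheta(t)}f_t',\zeta\rangle$ converges for each $\zeta\in C_c^\infty(\R)$.

Let $\zeta$ be supported in $(-y_0,y_0)$, let $t\geq2y_0+1$, and put $J_t=(t-y_0,t+y_0)$. Since $\pa_rA=Q/r^2$, the function $a(t,y)=A(t,t-y)-A(t,t)$ satisfies $\norm{a(t)\zeta}_{H^1}\les_\zeta t^{-2}\norm{Q(t)}_{L^2(J_t)}$. By \eqref{Z},
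\[
\Big|\frac d{dt}\langle e^{i\vartheta(t)}f_t',\zeta\rangle\Big|\les_\zeta t^{-2}\norm{K(t)}_{L^2(J_t)}\big([f_t]+\norm{\psi(t)}_{L^2(J_t)}\big),
\]
where $K=\lim K_n$. The region $\{T\leq t\leq2T,\ r\in J_t\}$ has area $2y_0T$ and is covered by $O(1)$ cells. The norms of $K$ and $\psi$ in $L^4(dt\,dr)$ on this region are therefore $O(T^{1/2})$. By H\"older's inequality, the integral of the right side over $[T,2T]$ is $O(T^{-1/2})$. This is summable over dyadic $T$, and \eqref{scatter} follows.

By \eqref{newton}, $-tA(t,t)$ is a phase invariant quadratic form in $\vec\phi(t)$, bounded on $\HH$ uniformly in $t$. Evaluated on a free wave with smooth data, it converges to the charge of that wave, because the charge density is bounded in $L^1$ and supported in $|r-t|\leq C$. By density the same holds for $\vec S(t)\Phi_+$, whose charge is $Q_\infty$ by \eqref{scatter}. Hence $tA(t,t)\to-Q_\infty$, which gives \eqref{phase}. \qed

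\section{Decomposition of the data and spacetime estimates}\label{spacetime}

It remains to prove Proposition \ref{apriori}. We shall derive it from the following bound in a bounded region.

\begin{proposition}\label{triangle}
Let $I$ be a bounded interval. Consider reduced solutions over $I$ whose data $f_n$ converge in $H^{1/2}(I)$. Then $\limsup_n\norm{\chi_n}_8<\infty$.
\end{proposition}

\subsection{Reduction of Proposition \ref{apriori} to a bounded region}
By \eqref{norms} and time reversal, it suffices to consider reduced solutions over $\R$ whose data $f_n\in C_c^\infty$ converge in $\dot H^{1/2}$, and to show that $\norm{\chi_n\one_\Omega}_8$ is bounded along a subsequence.

Let $M=1+\sup_n[f_n]$ and $P=P_{U_0,\infty}$. By \eqref{besov}, $\sup_n\norm{\delta f_n\one_P}_8\to0$ as $U_0\to-\infty$. We can thus fix $U_0<0$ so that, by \eqref{linear},
\[
\norm{\chi_n\one_{P_{U,V}}}_8\leq1\quad\Longrightarrow\quad\norm{\chi_n\one_{P_{U,V}}}_8\leq\tfrac12\qquad(U\leq U_0,\ V<\infty).
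\]
The norm is continuous in $U$ and vanishes for $U\leq-V$. Hence $\norm{\chi_n\one_P}_8\leq1$ for all $n$. By Proposition \ref{stability}, $K_n\one_P$ converges in $\norm\cdot_*$ and $\chi_n\one_P$ converges in $L^2(\mu)$.

For $u\geq U_0$ we change the gauge. Let $\Xi_n(v)=\int_{U_0}^v\theta_n(U_0,v')\,dv'$ and
\[
\chi_n^\sharp=e^{i\Xi_n}\chi_n,\quad\theta_n^\sharp=\theta_n-\theta_n(U_0,\cdot),\quad G_n^\sharp=e^{i\Xi_n}\big(G_n-G_n(U_0,\cdot)\big),\quad f_n^\sharp=\chi_n^\sharp(U_0,\cdot).
\]
Together with $Q_n$, these functions solve \eqref{system}, and $\theta^\sharp_n=G^\sharp_n=0$ on $\{u=U_0\}$. We have $(f_n^\sharp)'=e^{i\Xi_n}(f_n'+G_n(U_0,\cdot))$, so an integration by parts gives
\[
|\delta f_n^\sharp|\leq|\delta f_n|+\TT_{K_n\one_P}\big(|\delta f_n|+|\chi_n|\one_P\big)\qquad\text{for }U_0\leq u<v .
\]
The right side converges in $L^2(\mu)$. By Lemma \ref{compact}, a subsequence of $f_n^\sharp$ converges for the seminorm $[\,\cdot\,]_{(U_0,\infty)}$.

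Now apply the M\"obius map $y\mapsto-1/(y-U_0+1)$ to both $u$ and $v$. It preserves $\mu$, and hence the seminorms. It also preserves \eqref{system}, provided that we transform $f,\chi,Q$ as functions and $\theta\,dv$, $G\,dv$ as one-forms. For $u\geq U_0$ the set $\Omega$ is given by $v\geq\max(-u,0)$, so its image has the form required in Definition \ref{reduced}. We obtain reduced solutions over $(-1,0)$ whose data, after subtracting their means, converge in $H^{1/2}(-1,0)$. Proposition \ref{triangle} then bounds $\norm{\chi_n\one_{\{u\geq U_0\}}}_8$ for all large $n$ in the subsequence, as required.

The rest of this section is devoted to Proposition \ref{triangle}.

\subsection{Decomposition of the data and of the charge}
Using a bounded extension operator, we may assume that $f_n\to f_\infty$ in $H^{1/2}(\R)$. Let $M=1+[f_\infty]$. Let $\eta>0$ be a small constant depending only on $\lambda$, and put
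\[
\ep=\min(\eta^4,M^{-8}).
\]
For dyadic $N\geq4$ set $c_N=\int\min(|\xi|^2/N,N)|\widehat{f_\infty}(\xi)|^2d\xi$. Then $\sum_Nc_N\les M^2$, and hence $\liminf_{N\to\infty}c_N\log N=0$. Let $\varphi$ be the part of $f_\infty$ with frequencies $|\xi|\leq N$, and let $\Lambda=\log N$. We dilate $u$, $v$ and $I$ by the factor $N/\Lambda$, which preserves \eqref{system} and $\mu$. In the new variables,
\[
\norm{\varphi'}_{L^2}^2+\Lambda^2\norm{f_\infty-\varphi}_{L^2}^2\les c_N\log N .
\]
We can therefore fix $N$ such that, for all large $n$, the function $g=f_n-\varphi$ satisfies
\begin{equation}\label{split}
\norm{\varphi'}_{L^2}+[g]+\Lambda\norm g_{L^2}\leq\ep,\qquad[\varphi]\leq M,\qquad\log(2+|I|)\leq\Lambda .
\end{equation}
Here $I=(\alpha,\beta)$ is the dilated interval, which does not depend on $n$. From now on we drop the index $n$. By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{gLp}
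\norm g_{L^p}\les\ep\Lambda^{-2/p},\qquad2\leq p\leq8 .
\end{equation}

The charge carried by $g$ is $q(v)=\im\int_\alpha^v\bar gg'\,dy$. For $\alpha+1\leq v<\beta$ we write
\[
q=q_1+q_2,\qquad q_1(v)=\int_{v-1}^vq(y)\,dy .
\]

\begin{lemma}\label{charge}
We have $\norm{q_1'}_{L^1}+\norm{q_2}_{L^2\cap L^4}+\norm{(\cA g)^{[1]}}_{L^2}\les\ep^2$.
\end{lemma}

\begin{proof}
The function $u\mapsto[g]^2_{(u,u+1)}$ is bounded by $[g]^2$ in $L^1$ and in $L^\infty$. By Lemma \ref{area}, it follows that $\norm{(\cA g)^{[s]}}_{L^1\cap L^4}\les\ep^2$ for $0<s\leq1$. Since
\[
q(v)-q(u)=\cA g(u,v)+\im\big(\overline{g(u)}g(v)\big),
\]
the same bound holds for $q-q(\cdot-s)$. Taking $s=1$ gives the estimate for $q_1'$, and averaging in $s$ gives the estimate for $q_2$.
\end{proof}

\subsection{The energy inequality}
Fix $V\in(\alpha+1,\beta)$. For $\alpha\leq U\leq V$, divide the region $\{\alpha\leq u\leq U,\ u<v\leq V\}$ into
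\[
\Sigma=\{\ell\leq1\}\qquad\text{and}\qquad\cR=\{\ell\geq1\}.
\]
Unless an argument is shown, $g,\varphi,q_1,q_2$ are evaluated at $v$. Let $h=\varphi'+G$. On $\cR$ we define
\[
w=\chi-g,\qquad Y=Q-q_2-\im(\bar wg),\qquad W=Y^2+\tfrac\lambda2|w|^4,\qquad\rho=|w|+|g| .
\]
These quantities are chosen so that $g'$ disappears from the equations. Indeed, \eqref{system} gives
\begin{equation}\label{wY}
\pa_vw+i\theta w=h-i\theta g,\qquad\pa_vY=\im(\bar\chi h)+q_1'-\im\big(\overline{(h-i\theta\chi)}\,g\big),
\end{equation}
and
\[
\pa_u|h|^2=-2\ell^{-2}\one_\Omega\Big(Q\im(\bar\chi h)+\lambda|\chi|^2\re(\bar\chi h)\Big).
\]
We have $|Q-Y|\leq|q_2|+|g|\rho$ and $\big||\chi|^2\chi-|w|^2w\big|\les|g|\rho^2$. Therefore
\begin{equation}\label{local}
\big|\pa_u|h|^2+\ell^{-2}\one_\Omega\pa_vW\big|\les\ell^{-2}(e_1+\dots+e_5),
\end{equation}
where
\begin{gather*}
e_1=\one_\Omega|Y||q_1'|,\qquad e_2=\one_\Omega|Y||g||h|,\qquad e_3=\one_\Omega W^{1/2}|\theta||g|\rho,\\
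e_4=|q_2|\rho|h|,\qquad e_5=|g|\rho^2|h| .
\end{gather*}

In the rest of this subsection all integrals are restricted to $\cR$. We define
\begin{align*}
\cE={}&\sup_u\int|h|^2dv+\int|h^{[1]}|^2du+\sup_{L\geq1}\frac1L\iint_{L\leq\ell\leq2L}|h|^2\,du\,dv\\
&+\sup_v\int\one_\Omega\frac W{\ell^2}\,du+\iint\one_\Omega\frac W{\ell^3}\,du\,dv ,
\end{align*}
and we let $\mathcal I=\int(\ell^{-2}W)(u,\gamma(u))\,du$ be the flux through the boundary of $\Omega$. Integrate \eqref{local} over $\{u\leq u_0,\ v\leq v_0,\ \ell\geq L\}$, where $L\geq1$, and use $\ell^{-2}\pa_vW=\pa_v(\ell^{-2}W)+2\ell^{-3}W$. With the integrals on the left restricted to that set, we get
\begin{multline*}
\int_{u=u_0}|h|^2dv+\int|h^{[L]}|^2du+\int_{v=v_0}\one_\Omega\frac W{\ell^2}\,du+2\iint\one_\Omega\frac W{\ell^3}\,du\,dv\\
\leq\ep^2+\frac1{L^2}\int(\one_\Omega W)^{[L]}du+\mathcal I+C\sum_{j=1}^5\iint e_j\,d\mu .
\end{multline*}
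The case $L=1$ bounds every term of $\cE$ except the third. Averaging over $[L,2L]$ then bounds the third, since the average of $L^{-2}\int(\one_\Omega W)^{[L]}du$ is controlled by the last term of $\cE$. Thus
\begin{equation}\label{energy}
\cE\les\ep^2+\int W^{[1]}du+\mathcal I+\sum_{j=1}^5\iint e_j\,d\mu .
\end{equation}

\subsection{Uniform boundedness of the energy}
Let $\omega(u)=|w(u,u+1)|$ for $(u,u+1)\in\cR$, and set
\[
\mathcal N(U)=\cE^{1/2}+\norm\omega_{L^2}+\sup_\cR\frac{(|w|-\omega(u))_+}{\ell^{1/2}}+\norm{K\one_\Sigma}_* .
\]
This is a continuous function of $U$, and $\mathcal N(\alpha)\leq2\ep$.

\begin{lemma}\label{bootstrap}
If $\eta$ is small and $\mathcal N(U)\leq\eta$, then $\mathcal N(U)+\norm{\chi\one_\Sigma}_8+\norm\omega_{L^8}\les\eta^2$.
\end{lemma}

\begin{proof}
\emph{Step 1. The potential.} On $\cR$ the hypothesis gives
\begin{equation}\label{rho}
\rho\leq|g(v)|+\omega(u)+\eta\ell^{1/2}.
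\end{equation}
We integrate $|\pa_u\theta|\leq2\ell^{-2}\one_\Omega(|Y|+|q_2|+|g|\rho)$ in $u$ and apply the Cauchy--Schwarz inequality to the terms containing $Y$ and $\omega$. This yields
\begin{equation}\label{theta}
|\theta|\les\ell^{-1/2}\Gamma(v)\quad\text{on }\cR,\qquad\Gamma=\eta+|q_2|+|g|^2 .
\end{equation}
By \eqref{gLp} and Lemma \ref{charge},
\begin{equation}\label{Gamma}
\norm{\Gamma-\eta}_{L^4}\les\ep^2,\qquad\Lambda^{1/2}\norm{\Gamma g}_{L^2}+\norm{\Gamma g^2}_{L^2}\les\ep .
\end{equation}
By \eqref{wY} we have $\pa_v|w|\leq|h|+|\theta g|$. Hence
\begin{equation}\label{wbound}
|w|-\omega(u)\les(\cE^{1/2}+\ep)\,\ell^{1/2}\quad\text{on }\cR .
\end{equation}

\emph{Step 2. The region near the axis.} For $\alpha\leq v\leq\min(U+1,V)$, let $h_1(v)$ and $\theta_1(v)$ be the values of $h$ and $\theta$ at the point $(\max(\alpha,v-1),v)$, where the incoming ray enters $\Sigma$. Then $\norm{h_1}_{L^2}\leq\ep+\cE^{1/2}$. By \eqref{theta} and \eqref{Gamma}, the kernel
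\[
K_1=|K|\one_\Sigma+2|\theta_1(v)|\one_{\{1<\ell\leq2\}}
\]
satisfies $\norm{K_1}_*\les\eta$. Put $b=|\chi|\one_\Sigma$, $c=b+|\delta g|\one_\Sigma$ and $k=\one_\Sigma\int_u^v|h_1|\,dv'$. We repeat the proof of Lemma \ref{pointwise} with $g$ and $h$ in place of $f$ and $G$, integrating in $u$ only inside $\Sigma$. The terms containing $\theta_1$ are accounted for by the second part of $K_1$. On $\Sigma$ we obtain
\begin{gather}
b\leq|\delta g|+k+\TT_{K_1}b,\label{strip1}\\
|Q-\cA g|\leq\cS_{K_1}(b,c)+kc+\int_u^v|h_1(v')|\,c(u,v')\,dv'.\label{strip2}
\end{gather}
Young's inequality gives $N_pk(\ell)\leq\ell^{1/2}\norm{h_1}_{L^2}$. For small $\eta$ we deduce from \eqref{strip1}, \eqref{besov} and \eqref{T} that
\begin{equation}\label{strip3}
\norm c_{X^p}+\norm\omega_{L^p}\les\ep+\cE^{1/2}\les\eta,\qquad2\leq p\leq8 .
\end{equation}
By the Cauchy--Schwarz and Minkowski inequalities, $N_p$ of the last term in \eqref{strip2} is at most $\ell^{1/2}\norm{h_1}_{L^2}\norm c_{X^p}$. Together with Lemma \ref{rectangle}, this gives $\norm{(Q-\cA g)\one_\Sigma}_{X^p}\les\eta^2$ for $p=2,4$. In view of Lemmas \ref{area} and \ref{charge}, we conclude that
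\begin{equation}\label{strip4}
\norm{K\one_\Sigma}_*\les\eta^2,\qquad\int W^{[1]}du\les\eta^4 .
\end{equation}

\emph{Step 3. The flux $\mathcal I$.} For $v\leq\gamma(u)$ we have $\theta=G=0$, so $h=\varphi'$ and $w=\delta\varphi-g(u)$. Integrating the second equation in \eqref{wY} from $u+1$ to such a $v$, we find
\[
|Y(u,v)|\les|Y^{[1]}(u)|+|\cA\varphi(u,v)|+|g(u)|\,\big(|\delta\varphi(u,v)|+\ep\big)+\ep^2 .
\]
By \eqref{split} we have $|\delta\varphi|^2+|\cA\varphi|\les\ep^2\ell$. Also $\norm\varphi_{\dot H^{5/8}}\les M$, so that $|\delta\varphi|\les M\ell^{1/8}$. By Lemma \ref{area}, then, $|\cA\varphi|\les M^2\ell^{1/4}$ for $\ell\geq1$. Hence
\[
W(u,\gamma(u))\les W^{[1]}(u)+|g(u)|^4+\min(\ep^4\ell^2,M^4\ell^{1/2}).
\]
Along the curve $v=\gamma(u)$, $\ell$ decreases at least as fast as $u$ increases. Therefore
\begin{equation}\label{flux}
\mathcal I\les\eta^4+\int_1^\infty\min(\ep^4,M^4\ell^{-3/2})\,d\ell\les\eta^4+M^{8/3}\ep^{4/3}\les\eta^4 .
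\end{equation}

\emph{Step 4. The error terms.} All integrals are again over $\cR$. From the definition of $\cE$, \eqref{rho} and \eqref{split},
\[
\iint\frac{|h|^2}{\ell^{3/2}}\,du\,dv\les\eta^2,\qquad\int\frac{\rho^2}{\ell^2}\,du\les|g|^2+\Lambda,\qquad\int\frac{\rho^2}{\ell^{5/2}}\,du\les|g|^2+1 .
\]
The bound for $\sup_v\int\one_\Omega\ell^{-2}Y^2du$ gives
\[
\iint e_1\,d\mu\leq\eta\norm{q_1'}_{L^1}\les\ep,\qquad\iint e_2\,d\mu\leq\eta\norm g_{L^2}\norm{\ell^{-1}h}_{L^2(\cR)}\les\ep .
\]
By \eqref{theta}, \eqref{Gamma} and the bound for $\iint\one_\Omega\ell^{-3}W$,
\[
\iint e_3\,d\mu\les\eta\Big(\int\Gamma^2|g|^2\big(|g|^2+\Lambda\big)dv\Big)^{1/2}\les\ep .
\]
Similarly,
\[
\iint e_4\,d\mu\les\norm{\ell^{-3/4}h}_{L^2(\cR)}\Big(\int q_2^2\big(|g|^2+1\big)dv\Big)^{1/2}\les\ep .
\]
For $e_5$ we insert the three terms of \eqref{rho}. The last one is treated on each dyadic region $L\leq\ell\leq2L$ with $1\leq L\leq|I|$. This gives
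\[
\iint e_5\,d\mu\les\norm g_{L^6}^3\norm{\ell^{-1}h}_{L^2(\cR)}+\norm\omega_{L^2}^2\norm g_{L^2}\,\cE^{1/2}+\eta^2\sum_L\norm g_{L^2}\,\cE^{1/2}\les\ep .
\]
The sum has $O(\Lambda)$ terms, and this loss is compensated by the factor $\Lambda$ in \eqref{split}.

Inserting these bounds, \eqref{strip4} and \eqref{flux} into \eqref{energy}, we obtain $\cE\les\eta^4$. The lemma now follows from \eqref{wbound}, \eqref{strip3} and \eqref{strip4}.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{triangle}}
The implicit constant in Lemma \ref{bootstrap} depends only on $\lambda$. If $\eta$ is small enough, continuity in $U$ therefore gives $\mathcal N(V)\leq\eta$. For $U=V$, Lemma \ref{bootstrap} bounds $\norm{\chi\one_\Sigma}_8$ and $\norm\omega_{L^8}$, and \eqref{rho} gives
\[
\norm{\chi\one_\cR}_8\les\norm g_{L^8}+\norm\omega_{L^8}+|I|^{1/2}.
\]
These bounds are independent of $V$ and of $n$, for $n$ large. Letting $V\to\beta$, we obtain Proposition \ref{triangle}. This completes the proofs of Proposition \ref{apriori} and Theorem \ref{main}. \qed

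\end{document}
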